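# Subconvexity for twists of GL(n) and GL(n)×GL(n) L-functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a subconvex bound for $L(\frac12+it,\pi\times\pi'\otimes\chi)$, simultaneously in $t$ and in the squarefree conductor of $\chi$. Here $\pi$ and $\pi'$ are fixed cuspidal representations of $GL_n$ and $GL_m$ over $\mathbb Q$, with $m\mid n$. In particular, we obtain subconvexity in every rank for twists of standard $L$-functions by characters of prime conductor, and for $GL_n\times GL_n$ in the $t$-aspect.

## 1. Introduction

Let $\pi,\pi'$ be unitary cuspidal automorphic representations of $GL_n$ and $GL_m$ over $\mathbb Q$. Let $\chi$ be a primitive Dirichlet character of conductor $q$. The convexity bound for $L(\frac12+it,\pi\times\pi'\otimes\chi)$ is $(q(1+|t|))^{mn/4+\varepsilon}$.

**Theorem 1.** *Let $n\ge3$ and $m\mid n$. There is $\delta=\delta_n>0$ such that, for all $t\in\mathbb R$ and all primitive $\chi$ of squarefree conductor $q\geq 1$,*
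$$L(\tfrac12+it,\pi\times\pi'\otimes\chi)\ll_{\pi,\pi'}\big(q(1+|t|)\big)^{mn/4-\delta}.$$
*For $q=1$, any $\delta<m/(40n^2)$ is admissible.*

No hypothesis on ramification or temperedness is needed. Absorbing the 2-part of $\chi$ into $\pi'$, one also obtains all quadratic twists.

### Previous results

- For $m\le n\le2$, subconvexity is known in this generality by Michel–Venkatesh [MV]. For $GL_2\times GL_2$ of level one, Acharya–Sharma–Singh [ASS] obtained $|t|^{15/16+\varepsilon}$, and Blomer–Jana–Nelson [BJN] obtained $|t|^{2/3+\varepsilon}$.
- Twists of $GL_3$ by characters of prime conductor were treated by Blomer [Bl], Munshi [M1] and Holowinsky–Nelson [HoN]. For $GL_3\times GL_2$, see Munshi [M2] and Sharma [Sh].
- In general rank, Nelson [N] proved $t$-aspect subconvexity for $m=1$. Yang [Y] improved the exponent and treated the $t$-aspect for $m\mid n+1$.
- Hu–Nelson [HN2] treated $m=1$ when $q$ is a square. In [HN1, §1.2] they identify $n\ge4$ with prime conductor as "the remaining essential case" of the twist problem.
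- For general Rankin–Selberg $L$-functions there is the logarithmic saving of Soundararajan–Thorner [ST].

### What is new

To my knowledge, no power saving was previously known in either of the following cases of Theorem 1.

1. $L(\frac12,\pi\otimes\chi)$ for general $\pi$ on $GL_n$, $n\ge4$, and $\chi$ of prime or squarefree conductor.
2. $GL_n\times GL_m$ with $n\geq3$, $m\ge2$ and $m\mid n$, in either aspect. This includes $GL_n\times GL_n$. By [R], it also includes $L(\frac12+it,f\times g\times h\otimes\chi)$ for three $GL_2$ cusp forms with $f\boxtimes g$ cuspidal.

I do not treat $m\nmid n$ or general conductors. For $q>1$ the exponent $\delta_n$ is very small, and for $q=m=1$ Yang's exponent is better than ours.

### Method

The $GL_n\times GL_n$ Rankin–Selberg integral pairs two automorphic forms with a mirabolic Eisenstein series, which is a sum over lattice vectors. We choose test vectors for which the triangle inequality in this sum gives exactly the convexity bound. Any cancellation then gives subconvexity, with no amplifier.

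In the $t$-aspect, the sum is an exponential sum over a thin tube, and Weyl differencing suffices. In the $q$-aspect, it is a sum of matrices $A_v$ over a box of side $\sqrt q$. For $n=1$ this is a character sum of the kind estimated by Burgess. For $n\ge3$ we obtain cancellation from the failure of these matrices to commute.

The use of periods and test vectors follows [BR, MV, Ja, N], and Lemma 7.1 is a version of a result in [N, Part 3]. Passing from moments to stratifications is an idea of Xu [X]. Detecting irreducible perverse sheaves by mean squares is taken from Katz [K2].

Throughout, $\mathbb E$ denotes a uniform average and $\|\cdot\|$ the operator or vector norm. Implied constants may depend on $n,\varepsilon,\pi,\pi'$ and on degrees of polynomials.

## 2. Matrix-valued characters

Let $G=GL_n$ act on row vectors from the right. Let $N$ be the upper unipotent subgroup, $P_v$ the stabilizer of $v\neq0$, and $P=P_{e_n}$. Let $\mathcal X$ be the flag variety, of dimension $\nu=n(n-1)/2$.

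Fix a prime $p$ and a nontrivial character $\chi$ of $\mathbb F_p^\times$. For $Q=p^k$, extend $\chi$ to $\mathbb F=\mathbb F_Q$ by the norm. The group $G(\mathbb F)$ acts on $V=\ell^2(\mathcal X(\mathbb F))$ by $\rho(g)\xi(F)=\xi(Fg)$.

A matrix $g\in G$ with rows $r_1,\dots,r_n$ determines a triple
$$F=(\langle r_1\rangle\subset\langle r_1,r_2\rangle\subset\cdots),\qquad F'=(\langle r_n\rangle\subset\langle r_n,r_{n-1}\rangle\subset\cdots),\qquad v=\textstyle\sum r_i .$$
This is an open immersion $G\to\mathcal X^2\times\mathbb A^n$. Define an operator $A_v$ on $V$ by
$$A_v(F,F')=Q^{-\nu/2}\chi(\det g)$$
on the image, and $A_v(F,F')=0$ elsewhere. Then
$$\rho(g)A_{vg}\rho(g)^{-1}=\chi(\det g)A_v,\qquad A_{av}=\chi(a)^nA_v,\qquad A_0=0.\tag{2.1}$$

**Lemma 2.1.** *A triple $(F,F',v)$ outside the image is fixed by a one-parameter subgroup $\mathbb G_m\to G$ on which $\det$ is the identity character.*

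*Proof.* Choose a basis adapted to both flags. If the flags are opposite, some coordinate of $v$ vanishes. If they are not, two basis vectors occur in the same order in both flags. Adding a multiple of the earlier one to the later one, we can again make a coordinate of $v$ vanish. Now scale the corresponding basis vector. ∎

We use the following standard facts [Z]. For nondegenerate $\psi$, the representation $\tau=\mathrm{Ind}_{N(\mathbb F)}^{P(\mathbb F)}\psi$ is irreducible of dimension $\prod_{i<n}(Q^i-1)$. The only characters of $N(\mathbb F)$ it contains are nondegenerate. It occurs exactly once in $V$, inside the Steinberg representation $\mathrm{St}$, which has dimension $Q^\nu$.

Let $J$ be the projection onto $\mathrm{St}$. Let $J_v$ be the projection onto the copy of $\tau$ for $P_v$, and put $J_0=0$.

By Lemma 2.1, the $P_v$-maps between $V$ and its twist by $\chi\circ\det$ form a line. Since $\tau\otimes\chi\cong\tau$, the operator $A_v$ is a multiple of a partial isometry supported on $\tau$. Also $\|A_v\|_{HS}^2=Q^{-\nu}|P(\mathbb F)|=\dim\tau$ for $v\ne0$. With Schur's lemma this gives
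$$A_v^*A_v=A_vA_v^*=J_v,\qquad \mathbb E_{v\in\mathbb F^n}J_v=c_QJ,\qquad c_Q=\prod_{i=1}^n(1-Q^{-i})\ge\tfrac14.\tag{2.2}$$

For a primitive character $\chi=\prod\chi_p$ of squarefree conductor $q$, and $v\in\mathbb Z^n$, put $A_v=\bigotimes_{p\mid q}A_v^{(p)}$.

**Theorem 2.** *For $n\ge3$ there is $c=c_n>0$ such that, whenever $X_1,\dots,X_n\ge\sqrt q$ and $|b_v|\le1$,*
$$\Big\|\sum_{v\in\mathbb Z^n,\ |v_i|\le X_i}b_vA_v\Big\|\ll q^{-c}X_1\cdots X_n .$$

Sections 3–6 prove Theorem 2, and Sections 7–8 deduce Theorem 1.

## 3. From finite fields to small sets

A *Kummer function* on a scheme $\mathcal S$ of finite type over $\mathbb Z$ is a fixed integer linear combination of functions
$$s\longmapsto Q^{j/2}\sum_{u\in f^{-1}(s)(\mathbb F_Q)}\chi(\phi(u)).$$
Here $j\in\mathbb Z$, and $f:\mathcal U\to\mathcal S$ and $\phi:\mathcal U\to\mathbb G_m$ are morphisms of schemes of finite type over $\mathbb Z$. Such a function is defined for all $p,\chi,k$ at once. The class is closed under products, complex conjugation, pullback and summation over fibres. The entries of $A_v$ form a Kummer function.

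Fix $p$, $\chi$ and a Kummer function $t$. By the trace formula and [D1], $\mathcal S_{\mathbb F_p}$ is a finite union of smooth connected pieces $U$ with the following property. On each piece, $t$ is the trace function of an integer combination of distinct irreducible lisse sheaves, pure of integer weights. If $w$ is the largest weight that occurs, then
$$t\ll Q^{w/2}\ \text{ on }U(\mathbb F_Q),\qquad \limsup_{k\to\infty}Q^{-w-\dim U}\sum_{U(\mathbb F_Q)}|t|^2>0.\tag{3.1}$$
Indeed, the Cesàro mean over $k$ of the last expression is the sum of the squares of the coefficients of the sheaves of weight $w$.

At an $\mathbb F_p$-point we have $t=\sum n_i\alpha_i^k$, with nonzero integers $n_i$ and distinct $\alpha_i$. Call $e=\max\log_p|\alpha_i|\in\frac12\mathbb Z\cup\{-\infty\}$ the *exponent* of $t$. If $e$ is finite, the Cesàro mean of $Q^{-2e}|t|^2$ is a positive integer. By (3.1), **the exponent of a sum of $|t|^2$ over a variety is an integer or $-\infty$.**

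**Lemma 3.1.** *Given a Kummer function $t$, there are an integer $B$ and a finite stratification of $\mathcal S[1/B]$ with the following property. For all $p\nmid B$ and all $\chi$, on each stratum modulo $p$, the function $t$ is the trace function of a virtual lisse sheaf of total rank at most $B$.*

*Proof.* Invert a prime $\ell$. The complex $R(f,\phi)_!\overline{\mathbb Q}_\ell$ on $\mathcal S\times\mathbb G_m$ does not depend on $\chi$. By Noetherian induction, it suffices to treat a dense open subset of an integral $\mathcal S$ with generic point of characteristic zero.

After shrinking, $\mathcal S$ is regular, and the cohomology sheaves are lisse on a divisor finite étale over $\mathcal S$ and on its complement. By Abhyankar's lemma they are tame on every fibre. They remain tame after tensoring with the Kummer sheaf $\mathcal L_\chi$. Their compactly supported direct images on $\mathcal S_{\mathbb F_p}$ are therefore lisse [K1, 4.7.1], of bounded rank by the Euler–Poincaré formula. ∎

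For squarefree $r$, a *hypersurface modulo $r$* is a set
$$Z=\{v\in\mathbb Z^d: R_p(v)\equiv0 \bmod p\ \text{ for all }p\mid r\},$$
where the $R_p$ are nonzero homogeneous polynomials over $\mathbb F_p$ of bounded degree. A measure $\mu$ on $\mathbb Z^d$ is *$\theta$-spread* if $\mu(Z)\ll q^\varepsilon r^{-\theta}$ for all $r\mid q$ and all such $Z$. The constant may depend on $\varepsilon$ and the degree bound.

**Proposition 3.2.** *Let $C_z$, for $z=(x,y)\in\mathbb A^d\times\mathbb A^{d'}$, be contractions on $\ell^2(\mathcal Y(\mathbb F_Q))$ whose entries form a Kummer function. Suppose that $C_z$ is invariant under scaling $x$ and under scaling $y$. Suppose also that, for every $p$ and every nontrivial $\chi$,*
$$\limsup_{k\to\infty}\|\mathbb E_zC_z^*C_z\|<1,\qquad \limsup_{k\to\infty}\|\mathbb E_zC_zC_z^*\|<1.\tag{3.2}$$
*Let $\mu$ be a product of $\theta$-spread measures on $\mathbb Z^d$ and $\mathbb Z^{d'}$, with $0<\theta\le\frac12$. Then, for $q'\mid q$ and arbitrary contractions $B_z$,*
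$$\Big\|\int\Big(\bigotimes_{p\mid q'}C_z^{(p)}\Big)\otimes B_z\,d\mu(z)\Big\|\ll q^\varepsilon q'^{-\theta}.$$

*Proof.* **Step 1.** Fix $p$ and $\chi$, and let $\mathcal N$ be either average in (3.2). We claim that $\|\mathcal N\|\to0$ as $k\to\infty$.

The exponents of $t_j=\operatorname{tr}\mathcal N^j$ are non-increasing in $j$. If one of them is negative, the claim follows. Otherwise they are eventually equal to some $e$. The Cesàro means of $Q^{-2e}t_j^2$ are then positive integers, but (3.2) forces them to decrease geometrically in $j$. This is impossible.

**Step 2.** Fix an even integer $K$. For $j\le K$, let $Y_j=\cdots C_{z_3}C_{z_2}^*C_{z_1}$ be the alternating product of length $j$, and put $\Theta_j=\|Y_j\|_{HS}^2$. At $\mathbb F_p$-points $z_1,z_2,\dots$, the exponents $e_j$ of $\Theta_j$ are non-increasing and lie in $\mathbb Z\cup\{-\infty\}$. Also $e_0\le\dim\mathcal Y$.

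Let $p$ be large in terms of $K$, and fix $z_1,\dots,z_{j-1}$ with $e_{j-1}$ finite. By Lemma 3.1, $\Theta_j$ comes from a virtual lisse sheaf on a set $\{z_j:R(z_j)\ne0\}$, where $R\neq0$ has degree $O_K(1)$. We have $\Theta_j\le\Theta_{j-1}$ and $\mathbb E_{z_j}\Theta_j\le\|\mathcal N\|\Theta_{j-1}$. Step 1 therefore gives
$$\mathbb E_{z_j}\Theta_j^2=o(Q^{2e_{j-1}}).$$
By (3.1), all the weights are less than $2e_{j-1}$. Integrality then gives $e_j\le e_{j-1}-1$ whenever $R(z_j)\ne0$.

The set of $z_j$ where this inequality fails is invariant under the two scalings. It therefore lies in the zero set of a nonzero bihomogeneous component $R_j$ of $R$. Using the rank bound in Lemma 3.1, we conclude that over $\mathbb F_p$ itself
$$\|Y_K\|\ll_K p^{\dim\mathcal Y/2}\prod_{j:\,R_j(z_j)\ne0}p^{-1/2},\tag{3.3}$$
where $R_j$ depends only on $z_1,\dots,z_{j-1}$. For small $p$, (3.3) holds trivially with $R_j=1$.

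**Step 3.** If a nonzero bihomogeneous polynomial vanishes at $(x,y)$ modulo $p$, then either $x$ lies in a fixed hypersurface, or $y$ lies in a hypersurface depending on $x$. Hence the set where given polynomials $R^{(p)}$ vanish for all $p\mid r$ has $\mu$-measure $\ll q^\varepsilon r^{-\theta}$. Consequently
$$\int\prod_{p\mid q',\ R^{(p)}(z)\neq0}p^{-1/2}\,d\mu\ll q^\varepsilon\sum_{r\mid q'}(q'/r)^{-1/2}r^{-\theta}\ll q^{2\varepsilon}q'^{-\theta}.$$

Let $M$ be the operator in the proposition. Expand $(M^*M)^{K/2}$, apply (3.3) at each $p\mid q'$, and integrate over $z_K,\dots,z_1$ in turn. This gives
$$\|M\|^K\ll_K q^{\dim\mathcal Y/2+\varepsilon}q'^{-K\theta}.$$
Take $K$ large. ∎

## 4. Non-commutativity

In this section $n\ge3$, the prime $p$ and the character $\chi$ are fixed, and $k\to\infty$. Put $\|X\|_2^2=Q^{-\nu}\|X\|_{HS}^2$. For $v\ne0$, the operator $A_v$ differs from the unitary operator $A_v+1-J_v$ by $o(1)$ in this norm.

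Call four vectors *general* if any $\min(n,4)$ of them are linearly independent. Up to scaling the vectors, general quadruples form a single $G(\mathbb F)$-orbit. They make up a proportion $1-O(1/Q)$ of all quadruples.

**Lemma 4.1.** *For general $(a,b,c,d)$,*
$$\|A_aA_b^*A_cA_d^*-A_cA_d^*A_aA_b^*\|_2^2\to2.$$

*Proof.* By (2.1), we may take the quadruple to be defined over $\mathbb F_p$.

**Step 1: each word comes from an irreducible perverse sheaf.** Fix $v\ne0$. Let $j:O\to\mathcal X^2$ be the open set on which $A_v\neq0$, and let $\mathcal L$ be the Kummer sheaf on $O$ with trace function $Q^{\nu/2}A_v$.

The complex $Rj_*\mathcal L$ is equivariant for $(P_v,\mathcal L_\chi\circ\det)$. Restricting the equivariance to the subgroup in Lemma 2.1 shows that its stalks outside $O$ vanish. Thus the extension is *clean*: $j_!\mathcal L=Rj_*\mathcal L$. The same holds for the kernel of $A_v^*$.

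Consider the map
$$\mathcal X^5\times G^4\to(\mathcal X^2)^4,\qquad (x_0,\dots,x_4;g_1,\dots,g_4)\mapsto(x_{i-1}g_i,\,x_ig_i)_{1\le i\le4}.$$
It is smooth, as one sees by varying $g_1,x_1,g_2,x_2,\dots$ in turn. The pullback of the external product of the four kernels is therefore clean. By generic base change [D2, Th. finitude, 1.9], so is its restriction to the fibre over a sufficiently general point of $G^4$.

General quadruples form one orbit. It follows that the sheaf $\mathcal K$ on $\mathcal X^5$ with trace function
$$Q^{2\nu}A_a(x_0,x_1)A_b^*(x_1,x_2)A_c(x_2,x_3)A_d^*(x_3,x_4)$$
is the clean extension of a Kummer sheaf. So $\mathcal K[5\nu]$ is perverse and pure of weight $5\nu$.

Let $W$ be its direct image under the projection to $(x_0,x_4)$. The trace function $t_W$ is the kernel of $\pm Q^{2\nu}A_aA_b^*A_cA_d^*$. Hence $\sum|t_W|^2\sim Q^{5\nu}$.

By [BBD, §5.4], ${}^pH^i(W)$ is pure of weight $5\nu+i$ and geometrically semisimple. Let $i$ be the largest degree in which it is nonzero. The orthogonality relations [K2, §1.7] show that
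$$\limsup Q^{-5\nu-i}\sum|t_W|^2$$
is the sum of the squares of the multiplicities of the geometric constituents of ${}^pH^i(W)$. So $i=0$, and ${}^pH^0(W)$ is geometrically irreducible. Relative hard Lefschetz shows that the negative degrees vanish as well. Thus $W$ is a geometrically irreducible perverse sheaf.

The same applies to the second word. If the two sheaves are not geometrically isomorphic, orthogonality proves the lemma. Otherwise the two words are proportional over every $\mathbb F_Q$, for all general quadruples. We now rule this out.

**Step 2: the words are not proportional.** Fix $c\neq0$. Let $m_c$ be multiplication by the indicator function of the flags whose hyperplane contains $c$. Then $m_cA_c=0$. Proportionality would give $m_cA_aA_b^*A_cA_d^*=0$ for all general quadruples. Since $\operatorname{tr}m_c\sim Q^{\nu-1}$, it would follow that
$$\mathbb E_{a,b,d}\|m_cA_aA_b^*A_cA_d^*\|_{HS}^2\ll Q^{\nu-2}.\tag{4.1}$$

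Put
$$r_c=J-J_c,\qquad Y=\mathbb E_aA_a^*m_cA_a,\qquad Y'=\mathbb E_bA_b^*r_cA_b.$$
By (2.2), the left side of (4.1) equals $c_Q\big(c_Q\operatorname{tr}Y-\operatorname{tr}YY'\big)$.

The diagonal entries of $J$ are all equal, and $m_cJ_c=0$. So the four quantities
$$\operatorname{tr}m_c,\qquad \operatorname{tr}r_c,\qquad \operatorname{tr}(m_cr_c)=\operatorname{tr}(m_cJ),\qquad \operatorname{tr}Y$$
are all asymptotic to $Q^{\nu-1}$. In particular $\|m_c-r_c\|_{HS}^2=o(Q^{\nu-1})$, and $\|Y\|_{HS}^2\le\operatorname{tr}Y\ll Q^{\nu-1}$.

The operator $Y'$ commutes with $P_c$, satisfies $0\le Y'\le J$, and has trace $O(Q^{\nu-1})$. It therefore acts on the range of $J_c$ by a scalar $O(1/Q)$. Thus $Y'\le r_c+O(1/Q)$, and
$$\operatorname{tr}YY'\le\operatorname{tr}Ym_c+o(Q^{\nu-1}).$$
Finally, the entries of $A_a$ are bounded by $Q^{-\nu/2}$, so
$$\operatorname{tr}Ym_c=\mathbb E_a\|m_cA_am_c\|_{HS}^2\le Q^{-\nu}(\operatorname{tr}m_c)^2\ll Q^{\nu-2}.$$
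The left side of (4.1) is thus asymptotic to $Q^{\nu-1}$, a contradiction. ∎

Define $D_{v,u}=A_v^*A_u\otimes A_u^*A_v$. This operator is invariant under scaling $u$ or $v$.

**Proposition 4.2.** *Let $w=e_n$. For $(v,y)\in\mathbb F^n\times\mathbb F^{n-1}$, put*
$$C_{v,y}=(J_w\otimes J_w)\Big(\mathbb E_{a,b\in\mathbb F}D_{v,\,aw+b(y,0)}\Big)(J_w\otimes J_w).$$
*This family satisfies the hypotheses of Proposition 3.2.*

*Proof.* Only (3.2) needs proof. The adjoint of $C_z$ is its conjugate by the swap of tensor factors, so it suffices to consider $\mathcal N=\mathbb E\,C_z^*C_z$. Suppose that $\|\mathcal N\|\to1$ along a subsequence.

Let $\sigma$ be the projection onto the top eigenspace of $\mathcal N$, normalized to have trace one. It commutes with the diagonal action of $P$ and is supported on $\tau\otimes\tau$. Both of its partial traces therefore equal $J_w/\dim\tau$.

Put $\|X\|_\sigma^2=\operatorname{tr}(\sigma X^*X)$. For bounded $X$ we then have
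$$\|1\otimes X\|_\sigma=\|X\|_2+o(1)=\|X\otimes1\|_\sigma+o(1).$$
We may thus replace each $A_v$ by the unitary operator $A_v+1-J_v$, with errors $o(1)$ in mean square.

Choose $v,v',y$ uniformly, and choose $u,u'$ independently in the span of $w$ and $(y,0)$. The $D_{v,u}$ are contractions, and their average over $u$ has $\|\cdot\|_\sigma$ tending to $1$ in mean square. Hence $\mathbb E\|D_{v,u}-D_{v,u'}\|_\sigma^2\to0$. Multiplying on the left by $D_{v,u'}^*$ gives
$$\mathbb E\,\|A_{u'}^*A_u\otimes A_v^*A_{u'}A_u^*A_v-1\|_\sigma^2\to0.$$
Subtract the same relation for $v'$. The first tensor factor is unchanged, so
$$\mathbb E\,\|A_v^*A_{u'}A_u^*A_v-A_{v'}^*A_{u'}A_u^*A_{v'}\|_2^2\to0.$$
Thus $A_{u'}A_u^*$ asymptotically commutes with $A_vA_{v'}^*$. But $(u',u,v,v')$ is general with probability $1-O(1/Q)$. This contradicts Lemma 4.1. ∎

## 5. Covering a box by planes

Let $\mathcal B_n(X)=\mathbb Z^n\cap[-X,X]^n$. For a hypersurface $Z$ modulo $r$,
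$$|\mathcal B_n(X)\cap Z|\ll r^\varepsilon X^n(1/r+1/X).\tag{5.1}$$
This follows by induction on $n$. For each $p\mid r$, either the first $n-1$ coordinates lie in a hypersurface, or the last coordinate lies in boundedly many classes modulo $p$.

A sublattice of index $r$ in $\mathbb Z^2$ contains
$$O(1+XL/r)\tag{5.2}$$
coprime pairs $(a,\ell)$ with $|a|\ll X$ and $|\ell|\ll L$. The coprime pairs in a hypersurface modulo $r$ lie in $O(r^\varepsilon)$ such sublattices.

The next proposition improves on the term $1/X$ in (5.1), after a few points are removed. It also covers the box by planes containing more than $X$ points on average. Put $\kappa_1=1$ and $\kappa_n=\kappa_{n-1}/(4n^3)$.

**Proposition 5.1.** *For large $X$ there are sets $\mathcal G_n(X)\subset\mathcal B_n(X)$ with the following properties.*

*(a) $|\mathcal B_n(X)\setminus\mathcal G_n(X)|\ll X^{n-\kappa_n}$.*

*(b) $|\mathcal G_n(X)\cap Z|\ll r^\varepsilon X^{n-1-\kappa_n}$ for every hypersurface $Z$ modulo $r>X^{2-1/n}$.*

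*(c) Let $n\ge2$, and put*
$$U=X^{\kappa_n},\qquad L=U^{n+1},\qquad \Omega=X^nL^{2-n}/\log L.$$
*There are $Y\asymp XU^{-n}$ and a set $\mathcal W$ of $\gg U^{n(n-1)}$ primitive vectors of length at most $U^{n-1}$, with the following data. For each $w\in\mathcal W$ there are an isomorphism $\mathbb Z^n/\mathbb Zw\cong\mathbb Z^{n-1}$, a choice of lifts $y\mapsto\tilde y$, and a set $\mathcal T_w$ of $O(\Omega)$ triples $(y,a,\ell)$ satisfying*
$$y\in\mathcal G_{n-1}(Y),\qquad (a,\ell)=1,\qquad |a|\ll X,\qquad 0<\ell\le2L.$$
*For every $F\ge0$,*
$$\sum_{v\in\mathcal G_n(X)}F(v)\ll X^n\,\mathbb E_{w\in\mathcal W}\,\frac1\Omega\sum_{\mathcal T_w}F(aw+\ell\tilde y).$$

We record two consequences of these choices:
$$Y^{n-1}/\Omega\ll(XU)^{-1},\qquad Y^{1+\kappa_{n-1}}\gg XL.\tag{5.3}$$

*Proof.* For $n=1$, remove the origin. Now let $n\ge2$ and use induction.

**The directions.** The number of $w$ of length at most $U^{n-1}$ that are orthogonal to a primitive vector $x$ of length at most $cU$ is
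$$\ll\sum_xU^{(n-1)^2}/|x|\ll c^{n-1}U^{n(n-1)}.$$
Take $c$ small. By Minkowski's second theorem, a positive proportion of the primitive $w$ have an orthogonal lattice with a basis of vectors of length $O(U)$. Let $\mathcal W$ consist of these $w$, taken up to sign. Let $M_w$ be the matrix whose columns form such a basis. The map $v\mapsto vM_w$ is the required isomorphism.

Let $\ell\in[L,2L]$ be prime. Distinct $w,w'\in\mathcal W$ are not proportional modulo $\ell$. Otherwise any $n$ columns of $M_w$ and $M_{w'}$ would have determinant divisible by $\ell$ and of size $O(U^n)$. These determinants would vanish, forcing $w=\pm w'$.

**Proof of (a) and (c).** Let $\mathcal N(v)$ count the pairs $(w,\ell)$ for which $v$ is a nonzero multiple of $w$ modulo $\ell$. Its mean over the box is
$$\Lambda\asymp|\mathcal W|\,\Omega X^{-n}\asymp U^2/\log L.$$
It is a sum over $\ell$ of indicator functions. These are pairwise independent, up to a relative error $O(L^2/X)$. By Chebyshev's inequality, $\mathcal N(v)\ge\Lambda/2$ outside a set of $O(X^n/U)$ vectors.

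For each such pair, $vM_w=\ell y$ with $y\in\mathcal B_{n-1}(Y)$, if the constant in $Y$ is large enough. Whenever $y$ arises in this way, it has a lift with $|\tilde y|\ll X/L$: adjust the real lift $v/\ell$ by a multiple of $w$. Then $v=aw+\ell\tilde y$ with $|a|\ll X$ and $\ell\nmid a$.

Discard also every $v$ that has such a representation with $y\notin\mathcal G_{n-1}(Y)$. The number of these is
$$\ll|\mathcal W|\,Y^{n-1-\kappa_{n-1}}XL\ll X^n/U.$$
The remaining vectors form $\mathcal G_n(X)$, and their representations form the sets $\mathcal T_w$. This proves (a) and (c).

**Proof of (b).** Apply (c) to the indicator function of $Z$. For given $w$ and $y$, write $r=r_1r_2$, where $p\mid r_1$ exactly when $R_p$ vanishes identically on the span of $w$ and $\tilde y$. Then $y$ lies in a hypersurface $Z'$ modulo $r_1$, and $(a,\ell)$ lies in a hypersurface modulo $r_2$.

By (5.2) and (5.3), it suffices to show that
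$$Y^{1-n}|\mathcal G_{n-1}(Y)\cap Z'|\,(1+XL/r_2)\ll r^\varepsilon.$$
If $r_1>Y^{2-1/(n-1)}$, this follows from induction and (5.3). Otherwise $r_2\ge X^{1/n^2}$. By (5.1), the left side is then
$$\ll r^\varepsilon\Big(1+\frac{XL}r+\frac{XL}{Yr_2}\Big)\ll r^\varepsilon.\qquad∎$$

## 6. Proof of Theorem 2

### Cubes

Suppose that all the $X_i$ equal $X$. By periodicity we may assume $\sqrt q\le X\le q$. Use the notation of Proposition 5.1.

Let $\xi\in\bigotimes_{p\mid q}\mathrm{St}_p$ be a unit vector; the $A_v$ vanish on the orthogonal complement of this space. Parts (a) and (c) give
$$X^{-2n}\Big\|\sum b_vA_v\xi\Big\|^2\ll\frac1U+\mathbb E_{w}\,\mathbb E_{v\in\mathcal B_n(X)}\frac1\Omega\sum_{\mathcal T_w}|\langle A_{aw+\ell\tilde y}\xi,A_v\xi\rangle|.\tag{6.1}$$
For each $w$, write $\xi=\sum_{r\mid q}\xi_{w,r}$, where
$$\xi_{w,r}=\prod_{p\mid r}(1-J_w^{(p)})\prod_{p\mid q/r}J_w^{(p)}\,\xi .$$

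**Large $r$.** By (2.2), the family
$$C_w=(\mathbb E_vJ_v)(1-J_w)=c_QJ(1-J_w)$$
satisfies the hypotheses of Proposition 3.2, with $d'=0$. By (5.1), the uniform measure on $\mathcal W$ is $\theta$-spread with $\theta=\kappa_n/2$. Therefore
$$\mathbb E_w\|\xi_{w,r}\|^2\ll q^\varepsilon r^{-\theta}.\tag{6.2}$$

**Small $r$.** Fix $w,r,r'$, and put $\xi_1=\xi_{w,r}$ and $\xi_2=\xi_{w,r'}$. After a change of basis in $GL_n(\mathbb Z)$, we may take $w=e_n$. We have
$$|\langle A_u\xi_1,A_v\xi_2\rangle|^2=\langle D_{v,u}(\xi_1\otimes\xi_2),\,\xi_2\otimes\xi_1\rangle.$$
The left side is nonnegative. So we may extend the sum over $(a,\ell)$ to all of $\mathbb P^1(\mathbb Z/q)$, where each point is counted $O(1+XL/q)$ times by (5.2). At each prime $p\nmid rr'$ this produces $p^2/(p-1)$ times the operator $C_{v,y}$ of Proposition 4.2. At each other prime it produces the same factor times a contraction.

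The uniform measure on $\mathcal B_n(X)$ is $\frac12$-spread, by (5.1). So is $Y^{1-n}$ times counting measure on $\mathcal G_{n-1}(Y)$. To see this, use (5.1) for moduli up to $Y^2$, and use (b) and (5.3) for larger moduli. Proposition 3.2 now gives
$$\mathbb E_v\frac1\Omega\sum_{\mathcal T_w}|\langle A_{aw+\ell\tilde y}\xi_1,A_v\xi_2\rangle|^2\ll\frac{1+XL/q}{XU}\,q^{1+\varepsilon}\Big(\frac q{rr'}\Big)^{-1/2}\ll\frac{q^\varepsilon(rr')^{1/2}}U.$$

Use this bound and Cauchy–Schwarz when $r,r'\le U^{1/2}$, and use (6.2) otherwise. Then (6.1) is $\ll q^\varepsilon U^{-\theta/4}$. Since $U\ge q^{\kappa_n/2}$, this proves the theorem for cubes, with some saving $q^{-c_0}$.

### General boxes

Suppose that $X=X_n$ is the shortest side, and let $q^{-1/2}\le\beta\le1$. The vectors with $|v_n|<\beta X$ contribute $O(\beta\prod X_i)$.

The other vectors are covered by the images of $\mathcal B_n(X)$ under the shears $v_i\mapsto v_i+j_iv_n$ for $i<n$, with $|j_i|\ll X_i/(\beta X)$. Assign each vector to one such image, and apply (2.1) and the result for cubes. The total is
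$$\ll(\beta+\beta^{1-n}q^{-c_0})\prod X_i.$$
Take $\beta=q^{-c_0/n}$. ∎

## 7. The archimedean place

We use the following facts about irreducible generic unitary representations of $G$ over a local field [Be, Ba, GK, J].

- The norm $\|W\|^2=\int_{N\backslash P}|W|^2$ on the Whittaker model is $G$-invariant.
- Restriction to $P$ is injective, and its image contains $C_c^\infty(N\backslash P,\psi)$.
- Unitary parabolic induction preserves irreducibility.

Put $T=|t|+T_0$, where $T_0$ is a large constant, and put $\mathbf a=\operatorname{diag}(T^{n-1},\dots,T,1)$. Let $\bar B$ be the lower triangular subgroup of $GL_{n-1}(\mathbb R)\subset P(\mathbb R)$. Fix a nonzero $\phi_0\in C_c^\infty(\operatorname{Lie}\bar B)$. Let $\bar n(x)$ be the matrix with rows $e_1,\dots,e_{n-1},(x,1)$.

**Lemma 7.1.** *Let $\Pi$ be an irreducible generic unitary representation of $G(\mathbb R)$ with bounded infinitesimal character, and let $|t'|\le T$. Let $W$ be the unit vector whose restriction to $P$ is supported on $N\mathbf a\bar B$ and satisfies*
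$$W(\mathbf ab)=c_T\,\phi_0(\sqrt T(b-1))\,(\det b)^{it'},\qquad c_T>0.$$
*Then each Sobolev norm of $W$ is $T^{O(1)}$. Moreover, there is a bounded $\vartheta\in\mathbb R^{n-1}$, depending only on $t'/T$, such that*
$$\Pi(\bar n(x))W=e^{iT\vartheta\cdot x}F(\sqrt Tx),$$
*where every derivative of $F$ has norm $O(1)$.*

*Proof.* Give the matrix unit $E_{ij}$ the weight $i-j+1$. Let $\mathfrak I\subset U(\mathfrak g)$ be the right ideal generated by the elements $X-d\psi(X)$, for $X\in\mathfrak n$. Then $(DW)(1)=0$ for every $D\in\mathfrak I$ and every Whittaker function $W$.

The associated graded space of $U(\mathfrak g)/\mathfrak I$ is the ring of polynomials on the matrices $(x_{ij})$ with $x_{i,i+1}=2\pi i$ and $x_{ij}=0$ for $j>i+1$. The centre of $U(\mathfrak g)$ contains an element of weight $r$ whose symbol is the $r$-th coefficient of the characteristic polynomial. That coefficient is a nonzero multiple of $x_{n,n-r+1}$, plus a polynomial in the $x_{ij}$ with $j\le i<n$ and the $x_{nj}$ with $j>n-r+1$.

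By induction on the weight, $E_{nj}$ is therefore congruent modulo $\mathfrak I$ to a sum of products $zD$. Here $z$ is central, $D$ is a monomial in $\operatorname{Lie}\bar B$, and the total weight is at most $n-j+1$.

Now $\operatorname{Ad}(\mathbf a)(T^{-1}E_{ij})=T^{-(i-j+1)}E_{ij}$. Hence, for every $X\in\mathfrak g$,
$$(T^{-1}XW)(\mathbf a)=(D_XW)(\mathbf a),$$
where $D_X$ is a polynomial of bounded degree in the $T^{-1}E_{ij}$ with $j\le i<n$. Its coefficients are constants independent of $\Pi$, plus $O(1/T)$.

Apply this to the translates of $W$ by $P$. We find that $X$ acts on $W|_P$ by a differential operator. On the function $b\mapsto W(\mathbf ab)$, the operator $T^{-1}X$ acts near $b=1$ as
$$\sum_\alpha\big(c_\alpha(b)+O(1/T)\big)(T^{-1}\partial_b)^\alpha,$$
with smooth coefficients.

On vectors of the form in the lemma, it therefore replaces $\phi_0$ by $\lambda(X)\phi_0+T^{-1/2}\phi_1$. Here $\phi_1$ lies in a bounded subset of $C_c^\infty$, and the scalar $\lambda(X)$ depends only on $X$ and $t'/T$. Skew-adjointness gives $\operatorname{Re}\lambda(X)\ll T^{-1/2}$, so we may replace $\lambda(X)$ by its imaginary part.

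Iterating gives the Sobolev bounds. It also shows that every fixed product of operators $\sqrt T(T^{-1}X-\lambda(X))$ sends $W$ to a vector of norm $O(1)$. Take $i\vartheta_j=\lambda(E_{nj})$. ∎

For a lattice $\Lambda\subset\mathbb R^n$ with successive minima $\lambda_i$, let $\alpha(\Lambda)$ be the largest number of its points in a unit ball. Thus $\alpha(\Lambda)\asymp\prod(1+1/\lambda_i)$. Write $u=(\tilde u,u_n)$ and $u'=\tilde u/u_n$.

**Lemma 7.2.** *Let $\beta\in C^1$ be supported in $[-1,1]^{n-1}\times[\frac12,2]$, let $\vartheta$ be bounded, and put*
$$\Phi(u)=\beta(\tilde u,u_n/\sqrt T)\,u_n^{-int}\,e^{iT\vartheta\cdot u'}.$$
*There is $\eta=\eta_n>0$ such that, for all $g\in G(\mathbb R)$ and every residue class modulo a fixed $M$,*
$$\Big\|\sum_{v\equiv v_0\,(M)}\Phi(vg/\sqrt q)A_v\Big\|\ll\|\beta\|_{C^1}\,\alpha(\mathbb Z^ng)\,q^{n/2}T^{1/2}(qT)^{-\eta+\varepsilon}.$$
*If $q=1$, one may take $\eta=1/(20n)$.*

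*Proof.* Normalize $\|\beta\|_{C^1}=1$, and write $\alpha=\alpha(\mathbb Z^ng)$. We prove the bound twice, with the last factor replaced first by $q^{-c}$ and then by $q^{n/2}T^{-1/(20n)+\varepsilon}$. The minimum of the two gives the lemma.

**First bound.** The vectors $vg$ lie in a symmetric box $\mathcal K$ of volume $\asymp q^{n/2}T^{1/2}$ that contains the ball of radius $\sqrt q$. The successive minima of $\mathcal K$ with respect to $\mathbb Z^ng$ satisfy $\mu_i\le\lambda_i/\sqrt q$. In a suitable basis, the lattice points of $\mathcal K$ have coordinates $O(1/\mu_i)$. By Minkowski's second theorem,
$$\prod\max(1/\mu_i,\sqrt q)\ll\prod\mu_i^{-1}\max(1,\lambda_i)\ll\alpha\operatorname{vol}\mathcal K.$$
Now apply Theorem 2 and (2.1).

**Second bound.** Split $v$ into classes modulo $qM$, on which $A_v$ is constant. Put $X=\sqrt T$ and $H=X^{1/(10n)}$. It suffices to prove
$$\sum_{u\in u_0+\Lambda}\Phi(u)\ll\alpha(\Lambda)\,XH^{-1}\log T$$
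for every lattice $\Lambda$. We may assume that $T$ is large, so that $|t|\asymp T$.

Suppose first that no $d\in\Lambda$ satisfies
$$|\tilde d|_\infty\le H^{-3},\qquad 1\le|d_n|\le H^{3n-2}.$$
Cut the support of $\Phi$ into $O(X/H)$ boxes of dimensions $H^{-3}\times\dots\times H^{-3}\times H^{3n-2}$. The points in any one box are within distance $O(1)$ of each other, so the bound follows by counting.

Otherwise, choose such a $d$, and average the sum over the shifts $u\mapsto u+kd$ with $1\le k\le H^2$. The weight changes by $O(1/H)$. By Taylor's formula, the phase is a linear function of $k$ plus
$$\gamma Tk^2/u_n^2+O(H^{9n}/X),\qquad\text{where}\quad\gamma=\frac{nt}{2T}d_n^2-(\vartheta\cdot\tilde d)d_n.$$
Here $1\ll|\gamma|\ll H^{6n-4}$. By Weyl's inequality, the square of the absolute value of the average over $k$ is
$$\ll H^{-2}+H^{-4}\sum_{1\le h\le H^2}\min\Big(H^2,\operatorname{dist}\big(h\gamma T/(\pi u_n^2),\mathbb Z\big)^{-1}\Big).$$
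A unit interval of $u_n$ contains $O(\alpha(\Lambda))$ of the points. On such an interval, $h\gamma T/u_n^2$ varies by $O(H^{-2})$. We may therefore replace the sum over $u$ by $\alpha(\Lambda)$ times an integral over $u_n\asymp X$. Each minimum has integral $O(X\log T)$. Cauchy–Schwarz completes the proof. ∎

## 8. Proof of Theorem 1

We use the standard Rankin–Selberg theory as presented in [C]. Let $S$ be the set of primes at which $\pi$ or $\pi'$ ramifies. Absorbing the $S$-part of $\chi$ into $\pi'$, which leaves finitely many possibilities, we may assume that $q$ is coprime to $S$.

Let $\omega$ be the idele class character attached to $\chi$, multiplied by $|\cdot|^{it}$. Thus $\omega_p=\chi_p^{-1}$ on $\mathbb Z_p^\times$ for $p\mid q$. Put
$$\mathcal C=qT,\qquad k=n/m,\qquad \mathcal L(s)=L(\tfrac12+it+s,\pi\times\pi'\otimes\chi).$$
We may assume that $\mathcal C$ is large. A superscript $S$ means that the Euler factors in $S$ are omitted.

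### 8.1. Mass in the cusp

Write $g\in G(\mathbb A)$ as an element of $G(\mathbb Q)g_\infty G(\widehat{\mathbb Z})$. Let $\lambda_i$ be the successive minima of $\mathbb Z^ng_\infty$, rescaled to covolume one. Put $\operatorname{ht}(g)=\max(1/\lambda_1,\lambda_n)$.

The products $\prod_{\lambda_i<1}\lambda_i^{-1}$ and $\prod_{\lambda_i\ge1}\lambda_i$ are comparable, and one of them has at most $n/2$ factors. Hence
$$\alpha(\mathbb Z^ng_\infty)\ll\max(1,|\det g|^{-1})\operatorname{ht}(g)^{n/2}.\tag{8.1}$$

**Lemma 8.1.** *There is a fixed archimedean Sobolev norm such that, if $\varphi\in\pi$ is invariant under the principal congruence subgroup of level $M$, then*
$$\int_{\mathbb A^\times G(\mathbb Q)\backslash G(\mathbb A)}|\varphi|^2\operatorname{ht}^n\ll_\varepsilon M^{O(\varepsilon)}\|\varphi\|^{2-2\varepsilon}\|\varphi\|_{\rm Sob}^{2\varepsilon}.$$

*Proof.* The spherical mirabolic Eisenstein series at $s=1+\varepsilon$ is $\gg\lambda_1^{-n}$. Its integral against $|\varphi|^2$ unfolds to a partial Rankin–Selberg $L$-function, which is $O(1)$, times
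$$I(s)=\int_K\int_{N\backslash P}|W_\varphi(xk)|^2|\det x|^{s-1}\,dx\,dk.$$
Here $K$ is the maximal compact subgroup, and the integrals are over the places dividing $M\infty$.

Taking the residue at $s=1$, and using the local bounds of [LRS], gives $I(1)\ll M^\varepsilon\|\varphi\|^2$.

On the support of $W_\varphi$, the finite part of $|\det x|$ is at most $M^\nu$. At infinity, write $x$ in Iwasawa coordinates with diagonal part $(y_1,\dots,y_{n-1},1)$. Multiplication by $y_i/y_{i+1}$ is a constant multiple of differentiation by $\operatorname{Ad}(k^{-1})E_{i,i+1}$. Hence $I(2)\ll M^{\nu+1}\|\varphi\|^2_{\rm Sob}$.

Hölder's inequality $I(1+\varepsilon)\le I(1)^{1-\varepsilon}I(2)^\varepsilon$ now handles the weight $\lambda_1^{-n}$. For $\lambda_n^n$, apply the same argument to $\varphi({}^tg^{-1})$. ∎

### 8.2. Eisenstein series

Let $z\in(i\mathbb R)^k$ have distinct coordinates and lie in a small fixed neighbourhood $\mathcal O$ of $0$. Let $\Pi_z$ be induced from $\bigotimes_j\tilde\pi'|\cdot|^{-z_j}$. For a factorizable $\phi\in\Pi_z$, the Eisenstein series $\operatorname{Eis}(\phi,z)$ has Whittaker function [Sha]
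$$\mathcal R(z)^{-1}\prod_vW'_v,\qquad \mathcal R(z)=\prod_{i<j}L^S(1+z_j-z_i,\pi'\times\tilde\pi').$$
At the places in $S\cup\{\infty\}$, $W_v'$ is the Jacquet integral of $\phi_v$. At the other primes, the map $\phi_p\mapsto W_p'$ is normalized to send the unit spherical vector to the spherical Whittaker function $W_p^\circ$ with $W_p^\circ(1)=1$. When $k=1$, these are twisted cusp forms.

By irreducibility, each map $\phi_v\mapsto W'_v$ is a multiple of an isometry. For $p\notin S$, the factor is $\|W_p^\circ\|\ge1$. At infinity it is $\gg1$ on $\mathcal O$, by continuity of the Jacquet integral and Fatou's lemma.

Langlands' spectral decomposition [MW] gives Bessel's inequality. For rapidly decreasing $\Psi$ on $G(\mathbb Q)\backslash G(\mathbb A)$,
$$\int_{\mathcal O}\sup_{\|\phi\|\le1}|\langle\Psi,\operatorname{Eis}(\phi,z)\rangle|^2\,|dz|\ll\|\Psi\|^2.\tag{8.2}$$
Smooth vectors $\phi$ are allowed here, by [La].

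### 8.3. Local data

At each place we choose a function $f_v$ from $\mathbb Q_v^n$ to the Whittaker model of $\pi_v$, **independent of $z$**. We also choose a vector $W_v'$ for $\Pi_{z,v}$. The local integral is
$$Z_v(s)=\int_{N\backslash G}f_v(e_ng)(g)\,\overline{W_v'(g)}\,\omega_v(\det g)\,|\det g|^{1/2+s}\,dg.$$
Put $g_u=u_n\bar n(u')$, a matrix with last row $u$. In the coordinates $g=xg_u$ with $x\in N\backslash P$, the measure is $|\det g|^{-1}dx\,du$.

**Primes outside $S$ that do not divide $q$.** Take $f_p=1_{\mathbb Z_p^n}W_p^\circ$, and take $W'_p$ spherical. These places contribute $\prod_j\mathcal L^S(s+z_j)$.

**Primes in $S$.** Fix a section $\phi_p$ with $|W_p'(1)|\asymp1$ for $z\in\mathcal O$. Fix a principal congruence subgroup $K_p'$ that stabilizes it. Choose $W_p$ whose restriction to $P$ is supported on $N(P\cap K_p')$ and equals $1$ on $P\cap K_p'$. Put
$$f_p(u)=1_{e_nK_p'}(u)\,\pi(g_u)^{-1}W_p.$$
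Then $Z_p$ is independent of $s$, and $|Z_p|\asymp1$.

**Primes dividing $q$.** Both local representations are unramified principal series. So there are isometric $G(\mathbb Z_p)$-embeddings $\iota,\iota'$ of $\mathrm{St}$ into their Whittaker models. For an orthonormal basis $\xi_i$ of $\mathrm{St}$, take
$$f_{p,i}(u)=1_{\mathbb Z_p^n}(u)\,\iota(A_u\xi_i),\qquad W'_{p,i}=\iota'(\xi_i),$$
and let $Z_p$ be the sum over $i$ of the local integrals.

By (2.1), the summed integrand is right $G(\mathbb Z_p)$-invariant. It is supported on $PG(\mathbb Z_p)$, because $A_0=0$. Hence
$$Z_p(s)=\sum_i\int_{N\backslash P}\iota(A_{e_n}\xi_i)(x)\,\omega_p(\det x)\,\overline{\iota'(\xi_i)(x)}\,|\det x|^{s-1/2}\,dx,$$
where $\xi_i$ now runs over a basis of $\tau$.

The representation $\tau$ contains only nondegenerate characters of $N(\mathbb F_p)$. So the Whittaker function of a vector in $\tau$, restricted to $P$, is supported on $Na_pP(\mathbb Z_p)$, where $a_p=\operatorname{diag}(p^{1-n},\dots,p^{-1},1)$. The functions of level $p$ with this support form a single copy of $\tau$.

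Both $\xi\mapsto\iota(A_{e_n}\xi)\cdot\omega_p(\det)$ and $\xi\mapsto\iota'(\xi)$ are $P(\mathbb Z_p)$-equivariant isometries from $\tau$ onto that copy. By Schur's lemma, and since $|\det a_p|=p^\nu$,
$$Z_p(s)=\epsilon_p\,(\dim\tau)\,p^{\nu(s-1/2)},\qquad|\epsilon_p|=1.$$

**The real place.** Let $W$ be the vector of Lemma 7.1 for $\pi_\infty$ with $t'=0$. Let $W'$ be the vector for $\Pi_{z,\infty}$ with $t'=t$, and let $\vartheta'$ be its frequency, which is independent of $z$.

Take a bump function $\beta_0\ge0$ supported in a small fixed neighbourhood of $e_n$. Put $f_\infty(u)=f^0(u/\sqrt q)$, where
$$f^0(u)=\beta_0(\tilde u,u_n/\sqrt T)\,u_n^{-int}\,e^{iT\vartheta'\cdot u'}\,\pi(g_u)^{-1}W.$$
Rescaling by $\sqrt q$ multiplies the local integral by $q^{n/4+ns/2}$ and by a constant of modulus one.

On $x\in N\mathbf ab$ we have
$$W(x)|\det x|^{s-1/2+it}=T^{\nu(s-1/2+it)}(\det b)^{s-1/2}\,W'(x).$$
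Lemma 7.1 also gives
$$\Pi_z(\bar n(u'))W'=e^{iT\vartheta'\cdot u'}\big(W'+O(\sqrt T|u'|)\big).$$
Thus all the oscillation cancels. The variable $u$ ranges over a set of volume $\asymp\sqrt T$ on which $u_n\asymp\sqrt T$. So the local integral for $f^0$ is $T^{1/2+n^2(s-1/2)/2}$ times an entire function. That function is $O(1)$ for $|\operatorname{Re}s|\le2$. It is $\gg1$ in absolute value at $s=0$, provided the support of $\beta_0$ is small and $T_0$ is large.

**The product.** The product $Z(s)$ of the local integrals at $S$, at $q$ and at infinity is entire. For $|\operatorname{Re}s|\le2$,
$$Z(s)\ll Z_0\,\mathcal C^{n^2\operatorname{Re}s/2},\qquad|Z(0)|\gg Z_0,\qquad Z_0=q^{n^2/4+o(1)}\,T^{1/2-n^2/4}.\tag{8.3}$$
From now on, $i$ indexes the $q^\nu$ basis vectors of $\bigotimes_{p\mid q}\mathrm{St}_p$. The corresponding vectors $\phi_i\in\Pi_z$ have norm $O(1)$.

### 8.4. The period

For $u\in\mathbb A^n$, let $\mathbf f_i(u)\in\pi$ be the cusp form with Whittaker function $\prod_vf_v(u_v)$. Fix $h_0\in C_c^\infty(\mathbb R)$ with integral one. Let $h$ be its convolution with the indicator function of $[-\eta\log\mathcal C,\eta\log\mathcal C]$, where $\eta$ is as in Lemma 7.2. Define
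$$\Psi_i(g)=\omega(\det g)\,|\det g|^{1/2}\,h(\log|\det g|)\sum_{v\in\mathbb Q^n\setminus0}\mathbf f_i(vg)(g).$$

**Lemma 8.2.** $\displaystyle\sum_i\|\Psi_i\|^2\ll q^{\nu+n}\,T\,\mathcal C^{-\eta+\varepsilon}.$

*Proof.* By Lemma 7.1, $f^0(u)$ is a phase of the form in Lemma 7.2 times a compactly supported vector-valued function of $(\tilde u,u_n/\sqrt T)$. The derivatives of that function are bounded in norm. Expanding it in a Fourier series gives
$$f^0(u)=\sum_{j\in\mathbb Z^n}\Phi_j(u)W_j.$$
Here $\Phi_j$ is as in Lemma 7.2, with a weight of $C^1$-norm $O(1+|j|)$. The vectors satisfy $\|W_j\|\ll_A(1+|j|)^{-A}$ for every $A$, and $\|W_j\|_{\rm Sob}\ll T^{O(1)}$.

Take $g=g_\infty g_f$ with $g_f\in G(\widehat{\mathbb Z})$. Only $v\in\mathbb Z^n$ contribute. The data at $S$ take finitely many values, determined by $vg_f$ modulo a fixed $M$. So $\sum_v\mathbf f_i(vg)$ is a sum, over $j$ and over residue classes, of cusp forms
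$$\varphi_j[\mathbf A\xi_i],\qquad \mathbf A=\sum_{v\equiv v_0\,(M)}\Phi_j(vg_\infty/\sqrt q)\,A_{vg_f}.$$
Here $\varphi_j[\xi]\in\pi$ has component $W_j$ at infinity, $\iota(\xi)$ at $q$, and one of finitely many vectors at $S$.

The map $\xi\mapsto\varphi_j[\xi](g)$ is linear. Hence
$$\sum_i|\varphi_j[\mathbf A\xi_i](g)|^2\le\|\mathbf A\|^2\sum_i|\varphi_j[\xi_i](g)|^2.$$
On the support of $h$, Lemma 7.2 and (8.1) give
$$|\det g|\,\|\mathbf A\|^2\ll(1+|j|)^2\,q^nT\,\mathcal C^{-\eta+\varepsilon}\operatorname{ht}(g)^n.$$
Now integrate using Lemma 8.1, and sum over $j$ by the triangle inequality. ∎

Unfold the sum over $v$, and insert the Whittaker expansion of $\mathbf f_i(e_ng)$. With $\hat h_0(s)=\int h_0(x)e^{-sx}dx$, Mellin inversion gives
$$\overline{\mathcal R(z)}\sum_i\langle\Psi_i,\operatorname{Eis}(\phi_i,z)\rangle=\frac1{2\pi i}\int_{(2)}\hat h_0(s)\,\frac{\mathcal C^{\eta s}-\mathcal C^{-\eta s}}s\,Z(s)\prod_j\mathcal L^S(s+z_j)\,ds.$$

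Move the term with $\mathcal C^{\eta s}$ to $\operatorname{Re}s=-\frac12-\varepsilon$, and the other term to $\operatorname{Re}s=\frac12+\varepsilon$. The $L$-functions can have poles only if $q=1$. Those poles have $|\operatorname{Im}s|\asymp T$, where $\hat h_0$ is negligible. By absolute convergence, the functional equation and (8.3), the right side equals
$$Z(0)\prod_j\mathcal L^S(z_j)+O\big(Z_0\,\mathcal C^{n^2/4-\eta/2+\varepsilon}\big).$$

Put $\Delta(z)=\prod_{i<j}|z_i-z_j|$, so that $\Delta\mathcal R\ll1$ on $\mathcal O$. Apply Cauchy–Schwarz in $i$, then (8.2), Lemma 8.2 and (8.3). Since $2\nu+n=n^2$, we obtain
$$\int_{\mathcal O}\Delta(z)^2\prod_j|\mathcal L^S(z_j)|^2\,|dz|\ll\frac{q^{n^2}T\,\mathcal C^{-\eta+\varepsilon}}{Z_0^2}+\mathcal C^{n^2/2-\eta+\varepsilon}\ll\mathcal C^{n^2/2-\eta+2\varepsilon}.\tag{8.4}$$

### 8.5. The central value

Put $\lambda=\log^2\mathcal C$ and $F(s)=\mathcal L(s)e^{\lambda s^2}$. Let $M_0$ be the maximum of $|F|$ on $i\mathbb R$. Then $|\mathcal L(0)|\le M_0$, and we may assume $M_0\ge1$. By the convexity bound, the maximum is attained at a point $s_0=o(1)$, and $|F|\le e^\lambda$ on the lines $\operatorname{Re}s=\pm\frac14$.

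The three lines theorem gives $F\ll M_0$ for $|\operatorname{Re}s|\le1/\lambda$. Cauchy's estimate then gives $F'\ll\lambda M_0$ on $i\mathbb R$. Hence $|\mathcal L|\ge M_0/2$ on an interval $I\subset i\mathbb R$ around $s_0$ of length $\asymp1/\lambda$.

The quotient $\mathcal L^S(s)/\mathcal L(s)$ is a product of $O(1)$ factors $1-ap^{-s}$ with $p\in S$. On $I$, each factor is $\gg$ the distance from $s$ to some point. So on at least half of $I^k$,
$$\Delta(z)\prod_j|\mathcal L^S(z_j)|\ge M_0^k\,\lambda^{-O(1)}.$$
Inserting this in (8.4) gives $M_0^k\ll\mathcal C^{n^2/4-\eta/2+\varepsilon}$. Therefore
$$L(\tfrac12+it,\pi\times\pi'\otimes\chi)\ll\mathcal C^{\,mn/4-m\eta/(2n)+\varepsilon}.$$
For $q=1$ we may take $\eta=1/(20n)$, which gives the stated exponent. This proves Theorem 1. ∎

## References

- [ASS] R. Acharya, P. Sharma, S. K. Singh, *t-aspect subconvexity for GL(2)×GL(2) L-function*, arXiv preprint, 2020.
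- [Ba] E. M. Baruch, *A proof of Kirillov's conjecture*, Ann. of Math. 158 (2003).
- [BBD] A. Beilinson, J. Bernstein, P. Deligne, *Faisceaux pervers*, Astérisque 100 (1982).
- [Be] J. Bernstein, *P-invariant distributions on GL(N) and the classification of unitary representations of GL(N)*, Lecture Notes in Math. 1041 (1984).
- [BJN] V. Blomer, S. Jana, P. Nelson, *The Weyl bound for triple product L-functions*, arXiv:2101.12106.
- [Bl] V. Blomer, *Subconvexity for twisted L-functions on GL(3)*, Amer. J. Math. 134 (2012).
- [BR] J. Bernstein, A. Reznikov, *Subconvexity bounds for triple L-functions and representation theory*, Ann. of Math. 172 (2010).
- [C] J. Cogdell, *Lectures on L-functions, converse theorems, and functoriality for GL(n)*, Fields Inst. Monogr. 20 (2004).
- [D1] P. Deligne, *La conjecture de Weil II*, Publ. Math. IHÉS 52 (1980).
- [D2] P. Deligne, *SGA 4½*, Lecture Notes in Math. 569 (1977).
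- [GK] I. Gelfand, D. Kazhdan, *Representations of the group GL(n,K) where K is a local field*, in Lie groups and their representations (1975).
- [HN1] Y. Hu, P. Nelson, *Subconvex bounds for $U_{n+1}\times U_n$ in horizontal aspects*, arXiv:2309.06314.
- [HN2] Y. Hu, P. Nelson, *The subconvexity bound for standard L-function in level aspect*, arXiv:2503.12310.
- [HoN] R. Holowinsky, P. Nelson, *Subconvex bounds on GL(3) via degeneration to frequency zero*, arXiv:1801.08593.
- [J] H. Jacquet, *Distinction by the quasi-split unitary group*, Israel J. Math. 178 (2010).
- [Ja] S. Jana, *The second moment of GL(n)×GL(n) Rankin–Selberg L-functions*, Forum Math. Sigma 10 (2022).
- [K1] N. Katz, *Sommes exponentielles*, Astérisque 79 (1980).
- [K2] N. Katz, *Moments, Monodromy, and Perversity*, Ann. of Math. Studies 159 (2005).
- [La] E. Lapid, *A remark on Eisenstein series*, Progr. Math. 258 (2008).
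- [LRS] W. Luo, Z. Rudnick, P. Sarnak, *On the generalized Ramanujan conjecture for GL(n)*, Proc. Sympos. Pure Math. 66 (1999).
- [M1] R. Munshi, *The circle method and bounds for L-functions IV*, Ann. of Math. 182 (2015).
- [M2] R. Munshi, *Subconvexity for GL(3)×GL(2) L-functions in t-aspect*, arXiv:1810.00539.
- [MV] P. Michel, A. Venkatesh, *The subconvexity problem for GL(2)*, Publ. Math. IHÉS 111 (2010).
- [MW] C. Mœglin, J.-L. Waldspurger, *Spectral Decomposition and Eisenstein Series*, Cambridge (1995).
- [N] P. Nelson, *Bounds for standard L-functions*, arXiv:2109.15230.
- [R] D. Ramakrishnan, *Modularity of the Rankin–Selberg L-series, and multiplicity one for SL(2)*, Ann. of Math. 152 (2000).
- [Sh] P. Sharma, *Subconvexity for GL(3)×GL(2) twists*, with an appendix by W. Sawin, arXiv:1906.09493.
- [Sha] F. Shahidi, *Eisenstein Series and Automorphic L-functions*, AMS Colloq. Publ. 58 (2010).
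- [ST] K. Soundararajan, J. Thorner, *Weak subconvexity without a Ramanujan hypothesis*, Duke Math. J. 168 (2019).
- [X] J. Xu, *Stratification for multiplicative character sums*, IMRN (2020).
- [Y] L. Yang, *Relative trace formula, subconvexity and quantitative nonvanishing of Rankin–Selberg L-functions for GL(n+1)×GL(n)*, arXiv:2309.07534.
- [Z] A. Zelevinsky, *Representations of Finite Classical Groups*, Lecture Notes in Math. 869 (1981).
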